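\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\def\numequation{\addtocounter{subsubsection}{1}\begin{equation}}
\renewcommand{\theequation}{\thesubsubsection}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbf A}\newcommand{\B}{\mathbf B}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}\newcommand{\cV}{\mathcal V}\newcommand{\gM}{\mathfrak M}
\newcommand{\Lb}{\overline L}\newcommand{\ot}{\mathbin{\widehat\otimes}}
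\newcommand{\bd}{\mathrm{bd}}\newcommand{\inte}{\mathrm{int}}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Frac}{Frac}

\title{``Bounded substacks'' of moduli stacks of Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a closed substack of the Emerton--Gee stack which is flat and of finite type over $\Z_p$, and is purely of the largest possible dimension, parameterises twists of potentially semistable representations with regular Hodge--Tate weights. This characterises these representations without reference to period rings. The proof rests on a semistable reduction theorem for \'etale $(\varphi,\Gamma)$-modules.
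\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that the de Rham representations of the Galois group of a $p$-adic field are singled out by the geometry of the moduli stack of all its representations. Emerton and Gee proved that de Rham representations with regular weights sweep out closed substacks which are of finite type over $\Z_p$, and which are as large as such substacks can be. We prove the converse: up to twist, there are no others.

\subsection{Bounded substacks}

Let $K/\Q_p$ be an extension of degree $n$, let $\cO$ be the ring of integers in a sufficiently large finite extension $E/\Q_p$, and put
\[N_d:=nd(d-1)/2.\]
In \cite{EG21}, Emerton and Gee showed that a bound on the height cuts out an algebraic stack of finite type inside the Ind-algebraic stack of \'etale $\varphi$-modules. Building on this, they constructed in \cite{EG23} the stack $\cX_d=\cX_{K,d}$ of \'etale $(\varphi,\Gamma)$-modules of rank $d$, whose $\overline\Z_p$-points are the continuous representations $G_K\to\GL_d(\overline\Z_p)$. It is a Noetherian formal algebraic stack, and its underlying reduced substack is equidimensional of dimension $N_d$. It is not of finite type over $\cO$, as its special fibre is still a formal stack.

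\begin{df}
A closed substack $\cZ$ of $\cX_d$ is \emph{bounded} if it is a $p$-adic formal algebraic stack, flat and of finite type over $\cO$. It is \emph{of maximal dimension} if, for a smooth surjection $\Spf A\to\cZ$ of relative dimension $c$, every irreducible component of $\Spec A[1/p]$ has dimension $N_d+c$.
\end{df}

Thus the bounded substacks of maximal dimension are the ways of lifting a union of irreducible components of $\cX_{d,\mathrm{red}}$, with multiplicities, to characteristic zero. Their versal rings are quotients of Galois lifting rings, of the dimension that the Taylor--Wiles--Kisin method requires of a local condition at $p$.

For each regular Hodge type $\lambda$ and inertial type $\tau$, the potentially semistable stack $\cX_d^{\mathrm{ss},\lambda,\tau}$ is bounded of maximal dimension, by \cite[Thms.\ 4.8.12, 4.8.14]{EG23} and \cite{Kis08}. The special fibres of these stacks are the subject of the Breuil--M\'ezard conjecture. Our main result, which holds for all $p$, $K$ and $d$, is the following.

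\begin{theorem}\label{main}
Let $\cZ$ be a bounded substack of $\cX_d$ of maximal dimension. Then every $\overline\Z_p$-point of $\cZ$ is the twist by a character of a potentially semistable representation with regular Hodge--Tate weights.
\end{theorem}

It has the following consequences (see Subsection~\ref{ss:cors}).

\begin{cor}\label{cor:char}
A representation $G_K\to\GL_d(\overline\Z_p)$ is a twist of a de Rham representation with regular Hodge--Tate weights if and only if, after enlarging $E$, it lies on a bounded substack of maximal dimension.
\end{cor}

\begin{cor}\label{cor:class}
Let $\cZ$ be bounded of maximal dimension. Suppose that it has a smooth cover $\Spf A$ with $A$ reduced, and that the restriction of the determinant to inertia is constant on $\cZ$. Then, after enlarging $E$, the stack $\cZ$ is contained in a finite union of twists of stacks $\cX_d^{\mathrm{ss},\lambda,\tau}$ with $\lambda$ regular.
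\end{cor}

It is remarked in the introduction to \cite{EG21} that these moduli spaces resist direct construction. The next corollary shows that, unlike their versal rings, they cannot be constructed functorially from the profinite group $G_K$, since that group does not determine $K$ \cite{JR}.

\begin{cor}\label{cor:anab}
Let $\alpha:G_K\to G_{K'}$ be an isomorphism of profinite groups. Suppose that for every $d$ there is an isomorphism $\cX_{K',d}\to\cX_{K,d}$ over $\cO$ which is given by $\rho\mapsto\rho\circ\alpha$ on $\overline\Z_p$-points. Then $\alpha$ is induced by an isomorphism of fields.
\end{cor}

\begin{remark}
Theorem~\ref{main} is a global statement about $\cX_d$. The extensions of one character by another, with fixed restrictions to inertia and varying unramified twists, form a family of finite type and of dimension $N_2$, whether or not the weights are integral. What matters is that $\cZ$ is \emph{closed}, so that the family has to persist as the residual representation degenerates. We do not characterise the potentially semistable stacks of irregular weight, which have smaller dimension.
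\end{remark}

\subsection{Semistable reduction}

To make use of closedness we need to know which families have limits. A rank one $(\varphi,\Gamma)$-module for $\Q_p$ has a basis on which $\varphi$ acts by a scalar. For any $(\varphi,\Gamma)$-module $M$, we write $x_M$ for the scalar attached to the determinant of its induction to $\Q_p$, and call it the \emph{parameter} of $M$.

\begin{theorem}\label{ssred}
Let $R$ be a complete discrete valuation ring over the residue field of $\cO$, with fraction field $k$ and valuation $v$. An object $M$ of $\cX_d(k)$ extends to an object of $\cX_d(R)$ if and only if $v(x_M)=0$ and $v(x_{M'})\ge0$ for every submodule $M'\subseteq M$.
\end{theorem}

\subsubsection{Some remarks on the proof of Theorem~\ref{main}}
We study the $(\varphi,\Gamma)$-module $D$ over the Robba ring attached to the completed local ring of $\cZ$ at a generic point of its special fibre. The parameters of the submodules of $D$ turn out to be invertible functions on the generic fibre of a finite cover of $\cZ$. They take the place of the eigenvalues of a crystalline Frobenius.

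By Theorem~\ref{ssred}, the fibres of these functions behave like proper spaces, provided that we allow changes of lattice. This forces the Jordan--H\"older factors of $D[1/t]$ to be constant along the fibres. A dimension count then shows that $D$ is a generic successive extension of pieces, each of which is de Rham up to its own twist.

It remains to compare these twists. We do so by passing to a point where one of the parameters has the smallest absolute value. There $D$ is forced to have a submodule incompatible with its filtration, and a generic extension has such a submodule only if it is de Rham up to a single twist. The reader may wish to look at Subsection~\ref{ss:proof} first, taking the results cited there on trust.

\subsection{Earlier work, and the organisation of the paper}

The potentially semistable stacks have been studied closely; see for example \cite{EG23,Wang}, and \cite{EGH,Mik} for the analytic counterpart of $\cX_d$. We know of no earlier converse to their construction. The functions on sufficiently generic components of $\cX_{d,\mathrm{red}}$ were computed for unramified $K$ in \cite{HJKLW}, and the answer is in keeping with Theorem~\ref{ssred}.

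Section~\ref{s:prelim} contains preliminaries. In Section~\ref{s:red} we prove Theorem~\ref{ssred}, using Kedlaya's slope theorem \cite{Ked} in the way that Kisin does in \cite[\S1.3]{Kis06}, and combine it with Langton's method \cite{Lan}. Section~\ref{s:par} treats the parameters. It belongs to the circle of ideas on the continuation of crystalline periods (see \cite{KPX}), and Lemma~\ref{puncture} is a variant, with a different proof, of the local statement behind the theorem of Diao and Liu \cite{DL}. Section~\ref{s:rigid} proves the constancy of Jordan--H\"older factors, by a compactness argument in the style of Cartan--Serre and Kiehl. The estimates of Section~\ref{s:dim} are modelled on the mod $p$ estimates of \cite[\S5.5]{EG23}. The main results are proved in Section~\ref{s:main}.

\subsection{Notation and conventions}

\subsubsection{Coefficients}
We write $\varpi$ for a uniformiser of $\cO$ and $\F$ for its residue field. A \emph{coefficient field} is a complete discretely valued extension $L$ of $E$. Its ring of integers is $\cO_L$, its residue field $k_L$ may be infinite or imperfect, and reduction to $k_L$ is denoted $x\mapsto\bar x$. An object over the algebraic closure $\Lb$ means one over an unspecified finite extension of $L$.

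\subsubsection{Modules}
Let $\Gamma=\Z_p^\times$. We write $\A_A$ for the $p$-adic completion of $A((u))$, and $\cR_B$ for the Robba ring with coefficients in $B$, with $\varphi(u)=(1+u)^p-1$ and the usual action of $\Gamma$. As usual $t=\log(1+u)$, and $\nabla$ is the derivative of the action of $\Gamma$; it acts on $\cR_B$ as $t(1+u)\,d/du$. If $I$ is a closed interval, a superscript $I$ denotes sections over the annulus $v_p(u)\in I$.

We always regard a $(\varphi,\Gamma)$-module of rank $d$ for $K$ through its induction to $\Q_p$. It is then a $(\varphi,\Gamma)$-module, projective of rank $nd$ over $\A_A$ or $\cR_B$, with a compatible action of the finite \'etale algebra $\B$ induced from the trivial module. Submodules and morphisms respect $\varphi$, $\Gamma$ and $\B$. Ranks, duals and tensor products are taken over $\B$, but \emph{exterior powers and determinants are taken over $\A_A$ or $\cR_B$}. A \emph{module over $B$} means such an object over $\cR_B$. We write $\ad D=D\otimes D^\vee$, and $h^i$ for the dimension of the Herr cohomology group $H^i$.

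\subsubsection{Bounded stacks}\label{bdd}
Let $\Lambda$ be the ring of integers in a coefficient field. A \emph{bounded stack over $\Lambda$} is a flat $p$-adic formal algebraic stack $\cY$ of finite type over $\Lambda$, with a finite morphism to $\cX_{d,\Lambda}$. A \emph{chart} is a smooth surjection $\Spf A\to\cY$. The rings $A$ are excellent, so normalisation commutes with smooth morphisms, and $\cY$ has a normalisation which is again a bounded stack.

Suppose that $A$ is normal. A \emph{Shilov point} is a generic point $\xi$ of the special fibre of $\Spf A$. We write $L_\xi$ for the fraction field of the completed local ring at $\xi$, and $k_\xi$ for its residue field. An element of $A[1/p]$ lies in $A$ if and only if it is integral at every Shilov point. Smooth morphisms, and finite dominant ones, take Shilov points to Shilov points. Hence if $\cY$ is normal and connected, then $\cO(\cY)\to L_\xi$ is injective for each $\xi$.

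Given functions $h_1,\dots,h_r$ on a normal bounded stack $\cY$ over $\cO$, let $\Lambda$ be the completion at $(\varpi)$ of the polynomial ring $\cO[h_1,\dots,h_r]$. The base change of $\cY$ to $\Lambda$ is the \emph{Gauss fibre} of the $h_i$. It is a normal bounded stack over $\Lambda$, its charts being completed localisations of those of $\cY$. Its Shilov points are those of $\cY$ at which the $\bar h_i$ are algebraically independent over $\F$.

\section{Modules over the Robba ring}\label{s:prelim}

\subsection{Kernels in families}

Let $B$ be an affinoid algebra over a coefficient field, and let $V,W$ be Banach spaces over that field. We call a bounded $B$-linear map $\delta:B\ot V\to B\ot W$ \emph{left Fredholm} if there are bounded $B$-linear maps satisfying
\[1=\Theta\delta+\alpha\beta+\epsilon,\]
where the target of $\beta$ is a finite free module $B^m$, and $\|\epsilon\|<1$.

\begin{lemma}\label{fred}
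If $\delta$ is left Fredholm, then there is a finite matrix over $B$ whose kernel over any Banach $B$-algebra $B'$ is functorially identified with $\ker\delta_{B'}$. In particular $\ker\delta$ is a finite $B$-module, and its formation commutes with flat base change.
\end{lemma}
\begin{proof}
Multiplying by $(1-\epsilon)^{-1}$, we may assume that $\epsilon=0$. Then $\beta$ identifies $\ker\delta_{B'}$ with the set of $c\in B'^m$ such that $\delta\alpha c=0$ and $\beta\alpha c=c$. In a topological basis of $W$ these are linear equations with coefficients in $B$. Finitely many of them suffice, because $B$ is Noetherian.
\end{proof}

\begin{lemma}\label{eigen}
Let $D$ be a $\varphi$-module over $\cR_B$. Then the conclusions of Lemma~\ref{fred} hold for the functor $B'\mapsto D_{B'}^{\varphi=1}$.
\end{lemma}
\begin{proof}
Write $D$ as a summand of a free module. The equation to be solved becomes $e=\Phi\varphi(e)$, and it implies an equation $\varphi(e)=\Psi e$. Here $\Phi$ and $\Psi$ are matrices defined for $0<v_p(u)\le s$, say. Let $\psi$ be the usual left inverse of $\varphi$. Since $e=\psi(\Psi e)$, every solution converges on this whole annulus. Conversely, a solution over $I=[s/p,s]$ extends uniquely by the first equation. So we must show that
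\[\delta(e)=(e-\Phi\varphi(e),\ \varphi(e)-\Psi e)\]
is left Fredholm, as a map from functions on $I$ to functions on the circle $v_p(u)=s/p$.

Let $\pi_+,\pi_-,\pi_0$ be the projections onto the powers $u^i$ with $i>N$, $i<-N$, $|i|\le N$. Then
\[e=\pi_+\delta_1(e)+\pi_-\psi\delta_2(e)+\pi_0e+\pi_+\Phi\varphi(e)+\pi_-\psi(\Psi e).\]
We claim that the norms of the last two operators tend to zero as $N\to\infty$. We may approximate $\Phi$ and $\Psi$ by Laurent polynomials. For large $N'$, the terms of $e$ of degree greater than $N'$ contribute little to $\varphi(e)$, and the other terms contribute only in degrees at most $pN'$. Similarly the terms of degree less than $-N'$ are small on the circle, and the others contribute to $\psi(\Psi e)$ only in degrees bounded below.
\end{proof}

\subsection{Slopes and parameters}

Let $L$ be a complete discretely valued field, of either characteristic. We write $\cR^\inte\subset\cR^\bd\subset\cR_L$ for the series with integral, respectively bounded, coefficients. Then $\cR^\inte$ is a discrete valuation ring with fraction field $\cR^\bd$, and $\cR_L^\times=(\cR^\bd)^\times$. The degree of a $\varphi$-module is the valuation of the determinant of $\varphi$. We use the following results of Kedlaya \cite[Thm.\ 1.7.1, Props.\ 1.2.6, 1.2.7]{Ked}.

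\begin{theorem}\label{ked}
\emph{(1)} The graded pieces of the Harder--Narasimhan filtration of a $\varphi$-module over $\cR_L$ are pure. In particular, a $\varphi$-module of degree zero with no $\varphi$-submodule of negative degree has a basis in which the matrix of $\varphi$ is invertible over $\cR^\inte$.

\emph{(2)} Let $\Phi\in\GL_m(\cR^\inte)$. If $e\in\cR_L^m$ and $e-\Phi\varphi(e)$ is bounded, then $e$ is bounded. If $e$ has entries in the completion of $\cR^\bd$ and $e=\Phi\varphi(e)$, then $e$ has entries in $\cR^\bd$.
\end{theorem}

If $A$ is topologically of finite type over $\cO$, every $M\in\cX_d(A)$ is canonically overconvergent, by the main theorem of \cite{Por}, and so gives a module $D$ over $A[1/p]$. By base change, each $\cO_L$-point $\xi$ of a bounded stack over $\cO$, or of one of its Gauss fibres, gives both $M_\xi\in\cX_d(\cO_L)$ and a module $D_\xi$ over $L$. From now on all our bounded stacks will be of these kinds, or components of them. By Theorem~\ref{ked}(2),
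\[\Hom(M_\xi,M_{\xi'})[1/p]=\Hom(D_\xi,D_{\xi'}).\]

A rank one \'etale $(\varphi,\Gamma)$-module over $\A_A$, for any $p$-adically complete $A$, is the twist by an invertible $A$-module of the module attached to a unique character $\Q_p^\times\to A^\times$; see \cite[Prop.\ 7.2.17]{EG23} and \cite{Pham}. This defines the parameter $x_M\in A^\times$, as the value at $p$ of the character of $\det M$. A rank one $(\varphi,\Gamma)$-module over $\cR_L$ becomes \'etale on multiplying $\varphi$ by a scalar, so by Theorem~\ref{ked}(2) it too comes from a character. This defines $x_D\in L^\times$ for every module $D$ over a coefficient field. Parameters are multiplicative in exact sequences, and are unchanged by Tate twists.

The non-zero finitely generated ideals of $\cR_L$ which are $(\varphi,\Gamma)$-modules are generated by powers of $t$, and the eigenvectors of $\varphi$ in $\cR_L$ are the scalar multiples of these powers. Consequently, modules over $L$ form an abelian category of finite length once $t$ is inverted, and the subobjects of $D[1/t]$ correspond to the saturated submodules of $D$. We call the Jordan--H\"older factors of $D_{\Lb}[1/t]$ the \emph{constituents} of $D$. They determine $\det D$ up to a power of $t$, and so $x_D$ up to a power of $p$. Comparing determinants shows that no constituent is isomorphic to a non-trivial Tate twist of itself.

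\begin{df}
The \emph{parameters of a point} $\xi$ are the $x_F$, where $F$ is a saturated submodule of the base change of $D_\xi$ to any larger coefficient field.
\end{df}

\subsection{Weights}

Let $D$ be a module over $\Lb$, and let $\sigma:K\to E$ be an embedding, extended to $K(\mu_{p^\infty})\to\Lb$. Completing $D$ at a corresponding zero of $t$ gives a free $\Lb[[t]]$-module $D_\sigma^+$ of rank $\rk D$, on which $\nabla$ acts over $t\,d/dt$. Put $D_\sigma=D_\sigma^+[1/t]$. The \emph{weights} of $D$ at $\sigma$ are the eigenvalues of $\nabla$ on $D_\sigma^+/t$, so that the cyclotomic character has weight $1$. Galois descent in the cyclotomic tower gives the standard identification
\numequation\label{polar}
H^0(D[1/t]/D)=\bigoplus_\sigma(D_\sigma/D_\sigma^+)^{\nabla=0}.
\end{equation}
Filtering by powers of $t$, we see that the dimension of this space is at most the total number of weights of $D$ which are positive integers.

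\begin{lemma}\label{finite}
\emph{(1)} The saturated submodules of a module $D$ over $\Lb$ have only finitely many parameters. The eigenvalues of $\varphi$ on $\wedge^jD$ are finite in number modulo $p^\Z$.

\emph{(2)} If $D=D_\xi$, these eigenvalues are integral. The saturated submodules of $M_\xi$ correspond to those of $D_\xi$ whose parameter is a unit.
\end{lemma}
\begin{proof}
If $F$ is saturated, then its constituents and weights are among those of $D$, and together they determine $\det F$. An eigenspace of $\varphi$ is finite-dimensional by Lemma~\ref{eigen}, so it contains an eigenvector for $\Gamma$, which spans a constituent of $\wedge^jD$. This proves (1). The integrality in (2) holds because \'etale $\varphi$-modules are semistable. For the last claim, apply Theorem~\ref{ked}(2) to an eigenvector generating the determinant of the submodule.
\end{proof}

\begin{df}
We call $D$ \emph{regular} if each $D^+_\sigma$ has a basis of eigenvectors for $\nabla$, whose eigenvalues differ by non-zero integers. We write $D'\succ D''$ if all the weights of $D'\otimes D''^\vee$ are positive integers.
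\end{df}

There are characters of $G_K$ with any prescribed weights. So by \cite{Ber}, the module of a Galois representation is regular exactly when some twist of the representation is de Rham, or equivalently potentially semistable, with regular Hodge--Tate weights.

\begin{lemma}\label{regular}
\emph{(1)} If $D'\succ D''$ are regular, so is any extension of $D''$ by $D'$.

\emph{(2)} Let $D$ be a module over an affinoid domain $B$. If $D_L$ is regular for one injective map $B\to L$, then $D_{L'}$ is regular for every map $B\to L'$.
\end{lemma}
\begin{proof}
In (1), $\nabla$ is bijective on $(D'\otimes D''^\vee)^+_\sigma$, so the extension splits after completion. For (2), put $W=\ad D$ and $d=\rk D$. Regularity means that at each $\sigma$ the weights of $W$ are integers, that $0$ occurs exactly $d$ times, and that $W_\sigma^{\nabla=0}$ has dimension at least $d^2$. The first two conditions concern the Sen polynomial, which has coefficients in $B$. If the weights lie in $[-a,a]$, the third concerns the kernel of $\nabla$ on $t^{-a}W_\sigma^+/t^{a+1}W_\sigma^+$. This is the base change of a map of finite projective modules over a finite extension of scalars of $B$, so the kernel can only grow under specialisation.
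\end{proof}

\section{Semistable reduction}\label{s:red}

In this section we prove Theorem~\ref{ssred}, and deduce a valuative criterion for bounded stacks.

\subsection{Coefficients of characteristic $p$}

Let $R,k,v$ be as in Theorem~\ref{ssred}, and let $\pi$ be a uniformiser of $R$. Here $\varphi(u)=u^p$. Let $\cS$ be the ring obtained by inverting $u$ in the ring of analytic functions on the open unit disc over $k$. It is contained in both $k((u))$ and $\cR_k$, and $\cS\cap\cR^\bd=R((u))[1/\pi]$. The valuation in $\cR^\bd$ of a unit of $\cS$ is that of its lowest coefficient.

We will twice use \cite[Lem.\ 5.2.9]{EG21}: if $\Phi$ is an invertible matrix of Laurent series over $R$ or $k$, and $N$ is large, then any $\Phi'$ with $\Phi'\Phi^{-1}\equiv1\bmod u^N$ equals $g^{-1}\Phi\varphi(g)$ for a unique $g\equiv1\bmod u^N$.

\begin{lemma}\label{mahler}
Base change is an equivalence from free $\cS$-modules $M$ with an isomorphism $\varphi^*M\cong M$ to \'etale $\varphi$-modules over $k((u))$.
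\end{lemma}
\begin{proof}
Given $\Phi\in\GL_m(k((u)))$, we can rescale a basis vector to make $\det\Phi$ a monomial. Then $\Phi$ is the product of a diagonal matrix of monomials and of elementary matrices. Truncating the latter replaces $\Phi$ by an equivalent matrix in $\GL_m(k[u^{\pm1}])$.

For full faithfulness, suppose that $e=\Phi\varphi(e)$ with $\Phi\in\GL_m(\cS)$ and $e\in k((u))^m$. Write $e=e_0+u^Ne'$, with $e_0$ a Laurent polynomial, $e'$ a power series and $N$ large. Then $e'=b+\Phi'\varphi(e')$, where $b$ and $\Phi'$ are analytic on the disc and $\Phi'(0)=0$. Iteration shows that $e'$ converges near $0$, and the same equation then extends it to the whole disc.
\end{proof}

We write $M_\cS$ for the model of $M$ over $\cS$, and $M_\cR$ for its base change to $\cR_k$. By functoriality these carry actions of $\Gamma$ and $\B$ if $M$ does.

\begin{lemma}\label{extend}
Every saturated $\varphi$-submodule $F$ of $M_\cR$ has determinant generated by an element of $\wedge^jM_\cS$, where $j$ is its rank over $\cR_k$.
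\end{lemma}
\begin{proof}
Let $e$ generate $\det F$, and let $\Phi$ be the matrix of $\varphi$ on $\wedge^jM_\cS$. Then $e$ defines a map $[e]$ from an annulus $\rho<|u|<1$ to a projective space, with $[e](u^p)=[\Phi^{-1}e](u)$ near the boundary. The right-hand side therefore has zero derivative on the whole annulus, and so is a function of $u^p$ there. This extends $[e]$ to $\rho^p<|u|<1$, and by iteration to the punctured disc.

Line bundles on the punctured disc are trivial, by Lazard's theorem. So we may rescale $e$ to be analytic and nowhere zero on it. Then $\varphi(e)=a\Phi^{-1}e$ with $a$ a unit on the punctured disc, and thus in $\cS^\times$. For small $\rho$ this gives $|e|_{\rho^p}\le\rho^{-C}|e|_\rho$, with $C$ constant. Iterating, $e$ has polynomial growth at $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ssred}]
The ring $R((u))$ is a principal ideal domain contained in $\cS$. If $M$ extends over $R$, then $M_\cR$ is \'etale, and the stated conditions follow from Lemma~\ref{mahler}.

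Assume conversely that they hold. Then $M_\cR$ has degree zero. The first step $F$ of its Harder--Narasimhan filtration is stable under $\Gamma$, and also under $\B$, because $\B$ is pure of slope zero. By Lemma~\ref{extend} it corresponds to a submodule $M'$ of $M$, and $\deg F=v(x_{M'})\ge0$. By Theorem~\ref{ked}(1), some $U\in\GL_m(\cR_k)$ therefore takes a basis of $M_\cS$ to one in which $\varphi$ is invertible over $\cR^\inte$.

We claim that $U\in\GL_m(\cS)\GL_m(\cR^\bd)$. We may assume that $\det U=1$. Choose $\rho$ close to $1$ and not in $|k^\times|^\Q$. The Laurent series converging for $|u|=\rho$ form a field, in which the Laurent polynomials are dense. Using elementary matrices, we can multiply $U$ on the right by an element of $\mathrm{SL}_m(k[u^{\pm1}])$ so that $|U-1|_\rho<1$. Successive approximation gives $U=U_+U_-$, where $U_+$ and $U_-$ are invertible matrices of power series in $u$ and $u^{-1}$ respectively, converging for $|u|=\rho$. Then $U_-\in\GL_m(\cR^\bd)$, and $U_+=UU_-^{-1}$ lies in $\GL_m(\cS)$, as claimed.

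After changing basis by $U_+$, we have a model of the $\varphi$-module $M$ over $R((u))[1/\pi]$. Intersecting it with the lattice over $\cR^\inte$ gives an \'etale $\varphi$-module $\gM$ over $R((u))$ which is a model of $M$.

By Lemma~\ref{mahler} and Theorem~\ref{ked}(2), both $\Gamma$ and $\B$ preserve $\gM[1/\pi]$. In a basis of $\gM$, the matrix $G$ of $\gamma\in\Gamma$ satisfies $G^{-1}\Phi\varphi(G)=\gamma(\Phi)$. For $\gamma$ close to $1$, the lemma quoted above (existence over $R$, uniqueness over $k$) shows that $G$ is integral. Hence $\sum_\gamma\B\gamma(\gM)$ is finitely generated, and it is the required extension.
\end{proof}

\subsection{Changing the lattice}

\begin{lemma}\label{langton}
Let $v$ be a discrete valuation on $k_L$, and let $M\in\cX_d(\cO_L)$ be such that $v(\bar x_{M'})\ge0$ for all saturated $M'\subseteq M$. Then there is a chain $M=M_0\supset\dots\supset M_a$ in $\cX_d(\cO_L)$, with $\varpi_LM_i\subseteq M_{i+1}$, such that every submodule $F$ of the reduction $\overline M_a$ has $v(x_F)\ge0$.
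\end{lemma}
\begin{proof}
This is Langton's argument. Call $v(x_F)$ the degree of $F$. Let $F_i\subseteq\overline M_i$ be the smallest submodule of least degree. If this degree is negative, let $M_{i+1}$ be the preimage of $F_i$ in $M_i$. There is an exact sequence
\[0\to\overline M_i/F_i\to\overline M_{i+1}\to F_i\to0,\]
and the submodules of the first term have non-negative degree. So $\deg F_{i+1}\ge\deg F_i$, and if equality holds then $F_{i+1}\to F_i$ is onto.

If the process does not stop, we may renumber so that all the maps $F_{i+1}\to F_i$ are bijective. Let $g=\dim_{k_L((u))}\overline M_0/F_0$. Over the discrete valuation ring $\A_{\cO_L}$, the module $M_0/M_i$ has $g$ generators, is killed by $\varpi_L^i$ and has length $ig$. It is therefore free modulo $\varpi_L^i$. Hence $\bigcap M_i$ is saturated in $M_0$, with reduction $F_0$. As parameters are unchanged by isogeny, this contradicts the hypothesis.
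\end{proof}

\begin{prop}\label{valuative}
Let $\cY$ be a bounded stack over $\cO_{L_0}$, with chart $\Spf A$, and let $\xi\in\cY(\cO_L)$. Let $v$ be a discrete valuation on $k_L$, trivial on $k_{L_0}$. Suppose that $v(\bar x_{D_\xi})=0$, and that every parameter $x$ of $\xi$ lies in $L$ and has $v(\bar x)\ge0$. Then there are a coefficient field $L'\supseteq L$, an extension $v'$ of $v$ to $k_{L'}$, and a point $\xi':A\to\cO_{L'}$, such that:
\begin{enumerate}
\item $v'$ is non-negative on the image of $A$ in $k_{L'}$;
\item $D_{\xi'}$ is isomorphic to the base change of $D_\xi$;
\item $h(\xi')=h(\xi)$ for all $h\in\cO(\cY)$.
\end{enumerate}
In particular $v(\bar h(\xi))\ge0$ for all $h\in\cO(\cY)$.
\end{prop}
\begin{proof}
Enlarge $L$ so that $k_L$ is complete for $v$. By Lemma~\ref{finite}(2), we may apply Lemma~\ref{langton} to $M_\xi$. We claim that, after a finite extension, each $M_i$ comes from a point of $\cY$ satisfying (3).

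It suffices to treat $M_1$. Choose a basis $e_1,\dots,e_m$ of $M_0$ such that $e_1,\dots,e_b$, $\varpi_Le_{b+1},\dots,\varpi_Le_m$ is a basis of $M_1$. Consider
\[C=\cO_L\langle s,s'\rangle/(ss'-\varpi_L)\subset\cO_L\langle s^{\pm1}\rangle.\]
In the basis $e_1,\dots,e_b,se_{b+1},\dots,se_m$, the matrices of $\varphi$, $\Gamma$ and $\B$ have entries in $\A_C$, and the determinant of $\varphi$ is unchanged. So we obtain an object of $\cX_d(C)$ which is constant over $\cO_L\langle s^{\pm1}\rangle$, and whose fibre at $s'=1$ is $M_1$.

The pull-back of $\cY$ to $\Spf C$ is given by a finite $C$-algebra, and $\xi$ defines a map of $C$-algebras from it to $\cO_L\langle s^{\pm1}\rangle$. The image $C'$ is finite over $C$ and contains $C$. Each $h\in\cO(\cY)$ maps to the constant $h(\xi)$ in $C'$. Any point of $C'$ above $s'=1$ proves the claim.

By Theorem~\ref{ssred}, $\overline M_a$ extends over the valuation ring of $v$. Since $\cY\to\cX_{d,\cO_{L_0}}$ is finite, so does the reduction of the corresponding point of $\cY$. After a further extension, this valuation ring point lifts to the chart. By smoothness, the generic point of this lift deforms to a point $\xi'$ of the chart above the given point of $\cY$.
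\end{proof}

\section{Parameters of submodules}\label{s:par}

In this section we show that the parameters at the Shilov points of a bounded stack are the roots of a single polynomial. For a stack of crystalline representations, these roots would be products of eigenvalues of the crystalline Frobenius, up to powers of $p$.

\subsection{The polynomial of parameters}

\begin{theorem}\label{poly}
Let $\cY$ be a normal connected bounded stack over $\cO$. There is a monic polynomial $Q\in\cO(\cY)[X]$, with $Q(0)$ invertible in $\cO(\cY)[1/p]$, whose roots at each Shilov point $\xi$ are exactly the parameters of $\xi$.
\end{theorem}

Let $\Spf A$ be a connected component of a chart, let $B=A[1/p]$, and let $D$ be the corresponding module over $B$.

\begin{lemma}\label{integral}
Let $\xi$ be a Shilov point of $A$, let $L\supseteq L_\xi$, and let $x\in L$ be an eigenvalue of $\varphi$ on $\wedge^jD_L$. Then $x$ is integral over $B$, and is a unit in $B[x]\subset L$.
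\end{lemma}
\begin{proof}
By Lemma~\ref{eigen} there is a closed analytic subset $\Sigma\subset\Sp B\times\mathbb G_m$ whose points, over any complete field, are the pairs $(z,y)$ with $y$ an eigenvalue of $\varphi$ on $\wedge^jD_z$. We have $|y|\le1$ on $\Sigma$.

Choose a Noether normalisation $\cO\langle z_1,\dots,z_m\rangle\subset A$. Then $\xi$ lies over the Gauss point of the polydisc $\mathbb B^m$, and any analytic space with a point above the Gauss point has dimension at least $m$. So the image $\Sigma_1\subset\mathbb B^m\times\mathbb G_m$ of an irreducible component of $\Sigma$ through $(\xi,x)$ is an irreducible hypersurface.

In the coordinate $Y=1/y$, it is closed in $\mathbb B^m\times\mathbb A^1$ and misses $Y=0$. Tate algebras are factorial, so on each region $|Y|\le p^a$ it has a reduced equation with value $1$ at $Y=0$. Two consecutive equations differ by a unit congruent to $1$ modulo $p^aY$. They therefore converge to an entire equation $f(z,Y)$, with $f(z,0)=1$.

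For $i\ne0$ we have $p^i\Sigma_1\ne\Sigma_1$, because $y$ is bounded on $\Sigma_1$. So $\Sigma_1\cap p^i\Sigma_1$ has dimension less than $m$, and has no point above the Gauss point. By Lemma~\ref{finite}(1), $f$ thus has only finitely many zeros above the Gauss point. Hence it is a polynomial in $Y$, and $x$ is integral over $B$.

The complement of $x=0$ in $\Sp B[x]$ is irreducible of dimension $m$, and meets $\Sigma$ above the Gauss point. It is therefore contained in $\Sigma$. If $x$ had a zero on $\Sp B[x]$, we could map a disc to $\Sp B[x]$ so that $x$ vanished at the centre but not identically. This is excluded by Lemma~\ref{puncture} below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
Let $x=x_F$ be a parameter of a Shilov point of $A$, with $F$ of rank $j$ over the Robba ring, and put $B'=B[x]$. By Lemmas~\ref{integral} and~\ref{eigen}, the module $H=(\wedge^jD_{B'})^{\varphi=x}$ is finite over $B'$, and $H\otimes_{B'}L'=(\wedge^jD_{L'})^{\varphi=x}$ for every injective map $B'\to L'$.

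A vector $e\in H\otimes L'$ generates the determinant of a saturated submodule if and only if:
\begin{itemize}
\item it satisfies the Pl\"ucker relations;
\item its images under $\Gamma$, and under $\B$ acting by derivations, are proportional to $e$;
\item it does not lie in $t(\wedge^jD_{L'})^{\varphi=x/p}$.
\end{itemize}
Taking Laurent coefficients, we see that these conditions define a locally closed subscheme of the affine space $H\otimes\Frac B'$. It is non-empty, so it has a point over a finite extension of $\Frac B'$. Hence every conjugate of $x$ over $\Frac A$ is a parameter of every Shilov point $\xi$ of $A$, and is realised by a submodule defined over $\Lb_\xi$.

By Lemma~\ref{finite}(1) only finitely many minimal polynomials arise; let $Q_A$ be their product. Its coefficients lie in $B$ by normality, and in $A$ by Lemma~\ref{finite}(2). Its constant term is a unit in $B$. It is determined by the set of parameters of any one Shilov point, so the polynomials $Q_A$ are compatible with smooth morphisms of charts, and descend to $\cY$.
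\end{proof}

The same description of submodules lets us use Galois cohomology at a Shilov point.

\begin{lemma}\label{euler}
Let $\xi$ be as above, and let $W$ be obtained from subquotients of $D_{\xi,\Lb}$ by duals and tensor products, or be the kernel of a natural surjection between two such modules. Then the Herr cohomology of $W$ is finite-dimensional, and
\[h^2(W)=h^0(W^\vee(1)),\qquad h^0(W)-h^1(W)+h^2(W)=-n\rk W.\]
\end{lemma}
\begin{proof}
First, $W$ is the base change of a module over an affinoid $E$-algebra. Indeed, given a saturated submodule, scale its vector $e\in H\otimes L$ to have integral coordinates $c_i$ in a set of generators of $H$. Then $e$ is defined over the image of $B'\langle c_i\rangle$ in $L$, and satisfies the above equations there. On a rational neighbourhood of the given $L$-point it has no zero on a closed fundamental annulus for $\varphi$, and so it defines a submodule with projective quotient.

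Over an affinoid, the Herr complex is perfect and satisfies duality and the Euler characteristic formula \cite[Thms.\ 4.4.2, 4.4.5]{KPX}. It remains to see that it commutes with base change to $L$. By \cite[Thm.\ 3.1.1]{KPX}, $\gamma-1$ has a continuous inverse on the kernel of $\psi$ over $0<v_p(u)\le s$ for all small $s$, and this persists after base change. So over both rings the Herr complex may be computed on one such annulus, and then, gluing by $\varphi$, on $[s/p,s]$. There it is a bounded complex of projective Banach modules. Being perfect, it is continuously homotopy equivalent to a bounded complex of finite projective modules, and the claim follows.
\end{proof}

\subsection{Eigenvalues on a punctured disc}

\begin{lemma}\label{puncture}
Let $D$ be a $(\varphi,\Gamma)$-module for $\Q_p$ over a closed disc with coordinate $z$. Let $x$ be a non-zero function on the disc such that $D_z^{\varphi=x(z)}\ne0$ whenever $x(z)\ne0$. Then $x(0)\ne0$.
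\end{lemma}
\begin{proof}
Suppose that $x(0)=0$. Shrink the disc so that $x$ is a unit times a power of $z$, and so that $D^I$ is free, say of rank $m$, for some $I=[s/p^2,s]$ with $s$ rational.

By Lemma~\ref{eigen}, the eigenvectors form a non-zero vector bundle on the punctured disc, whose fibres embed in the $D_z$. The operator $\nabla$ acts on this bundle. Its eigenvalues are bounded, as it is a bounded operator on $D^I$, so its characteristic polynomial extends over $z=0$. After shrinking and passing to a ramified cover, this polynomial has an analytic root $w$. So for each $z\neq0$ there is $e_z\ne0$ with
\[\varphi(e_z)=x(z)e_z,\qquad\nabla e_z=w(z)e_z.\]

Put $h=v_p(x(z))$, and let $f(a)$ be the logarithm to base $p$ of the norm of $e_z$ on the circle $v_p(u)=a$. The function $f$ is convex on $I$, and the first equation gives $f(a/p)=f(a)+h+O(1)$ for $a=s$ and $a=s/p$. So for large $h$ the slopes of $-f$ at $s/p$ lie in $[c_1h,c_2h]$, for constants $c_1,c_2>0$. Rescale $u$ to a coordinate $U$ in which the circle $v_p(u)=s/p$ is $|U|=1$, and normalise $e_z$ to have Gauss norm $1$ there. Then its reduction $\bar e_z$ is a vector of polynomials in $U$, of degree between $c_1h$ and $c_2h$.

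Let $\cF=\Frac\mathbb C_p\langle U^{\pm1}\rangle$ and $\partial=d/dU$. The second equation gives $\partial^je_z=G_j(z)e_z$, for matrices over $\cF$ with $|G_j(z)-G_j(0)|=O(|z|)$ for $0\le j\le m$. Fix an integer $C>c_2/c_1$. For $H$ large, choose $z_0,\dots,z_m$ with $v_p(z_i)=C^iH$, and put $e_i=e_{z_i}$. The degrees of the $\bar e_i$ are then strictly increasing, and are $O(H)$. Choose a relation $\sum\lambda_ie_i=0$ over $\cF$, with $\max|\lambda_i|=1$. Then
\[\Bigl|\sum_i\lambda_i\partial^je_i\Bigr|=O(p^{-H})\qquad(0\le j\le m).\]

We now use the theorem of Dwork and Robba \cite{DR}: if $V\subset\cF$ is a $\mathbb C_p$-subspace of dimension at most $m+1$, and $N\ge1$, there are $g_0,\dots,g_m\in\cF$ of norm at most $N^m$ such that $\partial^N/N!=\sum g_j\partial^j$ on $V$. Applying this to each coordinate gives
\[\Bigl|\sum_i\lambda_i\,\partial^Ne_i/N!\Bigr|=O(N^mp^{-H}).\]
Let $i$ be the largest index with $|\lambda_i|=1$, and take $N=\deg\bar e_i$. The sum on the left reduces to $\bar\lambda_i$ times the leading coefficient of $\bar e_i$, so it has norm $1$. As $N=O(H)$, this is a contradiction for large $H$.
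\end{proof}

\section{Rigidity}\label{s:rigid}

A family of $(\varphi,\Gamma)$-modules over a proper space can be pushed forward to a single $(\varphi,\Gamma)$-module, after twisting by a vector bundle. Our stacks are not proper, and it is not clear that they have moduli spaces. We therefore replace the pushforward by the sections on a chart which respect finitely many of the isomorphisms supplied by Proposition~\ref{valuative}.

\subsection{Stacks with constant parameters}

\begin{theorem}\label{rigid}
Let $\cY$ be a normal bounded stack over $\Lambda=\cO_{L_0}$, with chart $\Spf A$. Suppose that the parameters of each Shilov point $\eta$ lie in $L_\eta$, and that their reductions are algebraic over $k_{L_0}$. Then there is a module $P$ over $L_0$ such that each $D_\eta[1/t]$ is a quotient of a sum of copies of $P_{L_\eta}[1/t]$.
\end{theorem}
\begin{proof}
Let $\pi$ be a uniformiser of $\Lambda$. For each Shilov point $\eta$, choose a normal projective model of $k_\eta$ over $k_{L_0}$. The image of $A$ in $k_\eta$ has poles along only finitely many prime divisors $v$ of this model. Proposition~\ref{valuative} applies to each such pair $(\eta,v)$, which we denote simply by $v$. It gives a field $L_v$, two maps $\eta_v,\eta'_v:A\to\cO_{L_v}$ of which the first is induced by $\eta$, and an isomorphism $D_{\eta_v'}\cong D_{\eta_v}$.

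\emph{A finiteness statement.} Suppose given, for each $v$, finitely many $l_{v,i}\in L_v$, and put $J_v=\sum_il_{v,i}\eta'_v(A)$. Let $A'$ be the set of $f\in A$ with $\eta_v(f)\in J_v+\pi\cO_{L_v}$ for all $v$. We claim that the image of $A'$ in $A/\pi$ is finite-dimensional.

Since $A$ is normal, $A/\pi$ embeds in $\prod_\eta\cO_{L_\eta}/\pi$. Filter each factor by the powers of a uniformiser. A graded piece of the image of $A'$ is then a subspace of $k_\eta$. As $A$ is Noetherian, this subspace lies in a finitely generated module over the image of $A$ in $k_\eta$. For the same reason, for each of our divisors $v$ on the model of $k_\eta$, it lies in a finitely generated module over the image of $\eta_v'(A)$ in $k_{L_v}$; so $v$ is bounded below on it. Its elements therefore have poles bounded by a fixed divisor on the projective model, which proves the claim.

We restate this as an identity of operators. Give all our Banach spaces the norms with values in $|\pi|^\Z$ defined by their evident lattices. Let $\Pi$ be a projection of $A[1/p]$ of finite rank and norm at most $1$, with $(1-\Pi)A'\subseteq\pi A$. For $f$ and $a=(a_{v,i})$ in $A[1/p]$, put
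\[\iota(f,a)=\Bigl(\pi f,\ \pi a,\ \bigl(\eta_v(f)-\textstyle\sum_il_{v,i}\eta'_v(a_{v,i})\bigr)_v\Bigr).\]
If $\|\iota(f,a)\|\le|\pi|$ then $f\in A'$. Hence $\|(1-\Pi)f\|\le\|\iota(f,a)\|$ always. Closed subspaces of our Banach spaces have orthogonal complements, so there is an $L_0$-linear map $\Theta$ of norm at most $1$ with
\numequation\label{parametrix}
f=\Pi f+\Theta\iota(f,a).
\end{equation}

\emph{Sections.} Let $B$ be an affinoid $L_0$-algebra. Let $\cF$ be a finite projective $A\ot B$-module, with isomorphisms $g_v:\eta_v'^*\cF\to\eta_v^*\cF$ over $L_v\ot B$. Put
\[H(\cF)=\{f\in\cF:\ \eta_v(f)=g_v\eta'_v(f)\text{ for all }v\}.\]
Write $\cF$ as the image of an idempotent matrix $\varepsilon$, and regard the $g_v$ as matrices. Then $H(\cF)$ is the kernel of $f\mapsto((1-\varepsilon)f,(\eta_v(f)-g_v\eta'_v(f))_v)$.

This map is left Fredholm. Indeed, choose $l_{v,i}\in L_v$ and matrices $b_{v,i}$ over $B$, of norm at most $1$, with $\|g_v-\sum_il_{v,i}b_{v,i}\|\le|\pi|$. Extend \eqref{parametrix} $B$-linearly and take $a_{v,i}=b_{v,i}f$. This is an identity of the required form, with $\|\epsilon\|\le|\pi|$. By Lemma~\ref{fred}, $H(\cF)$ is finite over $B$, and commutes with flat base change.

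\emph{The module $P$.} Let $D$ be the module over $A[1/p]$. Choose an annulus $0<v_p(u)\le s$ on which $D$ and the isomorphisms $D_{\eta'_v}\cong D_{\eta_v}$ are defined. Choose a classical point $u_0$ of it with $t(u_0)\ne0$, and let $\cV$ be the fibre of $D$ at $u_0$, a finite projective $A[1/p]$-module. For each closed subinterval $I$, set
\[P^I=H(\Hom_{A}(\cV,D^I)).\]
These modules are finite and torsion-free, and are compatible with restriction and with pull-back by $\varphi$. They inherit actions of $\varphi$, $\Gamma$ and $\B$ from $D$. So they form a module $P$ over $L_0$, and each element of $\cV$ gives a morphism $P_{L_\eta}\to D_\eta$.

On a small disc $\mathbb D$ around $u_0$, parallel transport for $t^{-1}\nabla$ gives a map $\cV\to D|_{\mathbb D}$ whose image generates. It is compatible with the isomorphisms $D_{\eta'_v}\cong D_{\eta_v}$, as these commute with $\nabla$. By flat base change it is therefore a section of $P$ over $\mathbb D$. So a finite set of generators of $\cV$ gives a morphism from a sum of copies of $P_{L_\eta}$ to $D_\eta$ whose image has full rank. It is surjective once $t$ is inverted.
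\end{proof}

\subsection{Derivations}

A continuous $E$-linear derivation $\partial$ of $L$ extends to $\Lb$, and acts on the Robba ring through the coefficients. A \emph{lift} of $\partial$ to $D$, or to $D[1/t]$, is a derivation over $\partial$ which commutes with $\varphi$, $\Gamma$ and $\B$. Base change along $1+\epsilon\partial$ gives a self-extension of $D$, with class
\[\kappa_D(\partial)\in H^1(\ad D).\]
The splittings of this extension are the lifts of $\partial$.

\begin{cor}\label{lifts}
In the setting of Theorem~\ref{rigid}, every continuous $L_0$-linear derivation $\partial$ of $L_\eta$ lifts to every constituent $S$ of $D_\eta$.
\end{cor}
\begin{proof}
Let $J_a$ denote base change along $\exp(\epsilon\partial):\Lb_\eta\to\Lb_\eta[\epsilon]/\epsilon^a$, followed by forgetting the action of $\epsilon$. This functor is exact, and takes $P_{\Lb_\eta}$ to a sum of copies of itself. So the Loewy length of $J_aS$ is at most the length of $P_{\Lb_\eta}[1/t]$, for all $a$. On the other hand, $J_aS$ has a composition series of length $a$ in which each subquotient of length two is $J_2S$. If $J_2S$ were non-split, $J_aS$ would be uniserial, and so of Loewy length $a$.
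\end{proof}

\section{Dimension estimates}\label{s:dim}

Throughout this section, $\xi$ is a Shilov point of a normal bounded stack over $\cO$, $L=L_\xi$, and $D,D',D''$ denote non-zero subquotients of $D_{\xi,\Lb}$. We fix a finite-dimensional $\Lb$-vector space $T$ of continuous derivations, and \emph{we assume that each element of $T$ lifts to each constituent of $D_\xi$}.

\subsection{The defect}

The \emph{defect} of $D$ is
\[\Delta(D)=N_{\rk D}-\dim\kappa_D(T)+h^0(\ad D).\]
It measures how far the dimension of the stack swept out by $D$ in the directions of $T$ falls short of $N_{\rk D}$.

\begin{lemma}\label{ext}
If $0\to D'\to D\to D''\to0$ is exact, then
\[\Delta(D)\ge\Delta(D')+\Delta(D'')-\dim\Hom(D',D''(1)).\]
If equality holds, then $\kappa_{D'}(\ker\kappa_{D''})=\kappa_{D'}(T)$, and $\kappa_D(T)$ contains the image of $H^1(D'\otimes D''^\vee)$.
\end{lemma}
\begin{proof}
Let $\mathfrak p\subset\ad D$ be the stabiliser of $D'$. It is an extension of $\mathfrak m=\ad D'\oplus\ad D''$ by $W=D'\otimes D''^\vee$. The map $\kappa_D$ factors through a map $\kappa_{\mathfrak p}:T\to H^1(\mathfrak p)$, which lifts $\kappa_{\mathfrak m}=(\kappa_{D'},\kappa_{D''})$. If $H\subseteq H^1(W)$ is the preimage of $\kappa_{\mathfrak p}(T)$, then
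\[0\to H^0(W)\to H^0(\mathfrak p)\to H^0(\mathfrak m)\to H\to\kappa_{\mathfrak p}(T)\to\kappa_{\mathfrak m}(T)\to0\]
is exact. Hence
\begin{align*}
\dim\kappa_D(T)-h^0(\ad D)&\le\dim\kappa_{\mathfrak p}(T)-h^0(\mathfrak p)\\
&\le\dim\kappa_{D'}(T)+\dim\kappa_{D''}(T)-h^0(\mathfrak m)+h^1(W)-h^0(W).
\end{align*}
Now use Lemma~\ref{euler} and the identity $N_{a+b}=N_a+N_b+nab$. Equality forces $H=H^1(W)$ and $\kappa_{\mathfrak m}(T)=\kappa_{D'}(T)\oplus\kappa_{D''}(T)$.
\end{proof}

\begin{lemma}\label{isotypic}
Suppose that $D[1/t]\cong S^{\oplus m}$ with $S$ simple. Then $\Delta(D)\ge m^2$.

If $\Delta(D)=1$, then $D$ is regular, and the following holds for each $\sigma$. Let $w$ be the lowest weight at $\sigma$, let $V=D_\sigma^{\nabla=w}$, and let $e$ span the line $V\cap D_\sigma^+$. If $T_0\subseteq T$ has the same image as $T$ under $\kappa_D$, then $V$ is spanned by $e$ and the vectors $\tilde\partial e$, where $\tilde\partial$ is any lift to $S$ of $\partial\in T_0$.
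\end{lemma}
\begin{proof}
Put $W=\ad D$ and $a=\rk D$. In the exact sequence
\[0\to H^0(W)\to H^0(W[1/t])\to H^0(W[1/t]/W)\to H^1(W)\to H^1(W[1/t]),\]
the second term has dimension $m^2$, and $\kappa_D(T)$ is killed by the last map. The weights of $W$ are the differences of those of $D$, so at most $N_a$ of them are positive integers. By \eqref{polar}, $\dim\kappa_D(T)-h^0(W)\le N_a-m^2$, as required.

Suppose that $\Delta(D)=1$. Then $m=1$, the weights at each $\sigma$ differ by non-zero integers, and $\kappa_D(T)=H^0(W[1/t]/W)$ has dimension $N_a$. Under this identification $\kappa_D(\partial)$ is, up to sign, the linear map $D\to D[1/t]/D$ induced by $\tilde\partial$.

For the moment let $V$ be the generalised $w$-eigenspace of $\nabla$, so that $D_\sigma=V((t))$. The lattice $D_\sigma^+$ is given by a complete flag in $V$, beginning with a line $\Lb e$. Let $\mathfrak b\subset\End V$ be the stabiliser of the flag. The summand of \eqref{polar} for $W$ at $\sigma$ is contained in $\End V/\mathfrak b$, and so equals it, by counting dimensions.

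Each $\tilde\partial$ commutes with $\nabla$, so it preserves $V$. Its commutator with the nilpotent operator $\nu=\nabla-w$ on $V$ is the scalar $-\partial w$, which vanishes, as we see by taking traces. For each $X\in\End V$ there is $\partial\in T_0$ such that $\tilde\partial-X$ preserves $D_\sigma^+$, and then $\tilde\partial e-Xe\in\Lb e$. So $e$ and the $\tilde\partial e$ span $V$. Since $\nu e=0$, it follows that $\nu=0$, and thus that $D$ is regular.
\end{proof}

\begin{prop}\label{defect}
We have $\Delta(D)\ge1$. If $\Delta(D)=1$, then $D[1/t]$ is uniserial, with constituents $S,S(-1),\dots,S(1-l)$ in that order, for some $S$ and $l$. The corresponding subquotients $G_1,\dots,G_l$ of $D$ are regular and satisfy $G_1\succ\dots\succ G_l$. In particular $D$ is regular.
\end{prop}
\begin{proof}
We show by induction on the rank that if a simple object $S$ occurs $m\ge1$ times in the socle of $D[1/t]$, then $\Delta(D)\ge(m^2+1)/2$. Let $D'\subseteq D$ correspond to $S^{\oplus m}$. If $D'=D$, we use Lemma~\ref{isotypic}. Otherwise put $D''=D/D'$, and let $s$ be the multiplicity of $S(-1)$ in the socle of $D''[1/t]$. By induction $\Delta(D'')\ge(s^2+1)/2$, even if $s=0$. By Lemmas~\ref{ext} and~\ref{isotypic},
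\[\Delta(D)\ge m^2+\frac{s^2+1}2-ms=\frac{m^2+1}2+\frac{(m-s)^2}2.\]

Suppose that $\Delta(D)=1$ and $D'\ne D$. Then $m=s=1$ and $\Delta(D')=\Delta(D'')=1$, equality holds in Lemma~\ref{ext}, and there is a non-zero map $\iota:D'\to D''(1)$. By induction the constituents of $D$ are as stated. They determine $S$, which was an arbitrary simple subobject, so $D[1/t]$ is uniserial.

It remains to show that $G_1\succ G_2$. Let $T_0=\ker\kappa_{D''}$, and lift $\partial\in T_0$ to $\partial''$ on $D''(1)$ and to $\tilde\partial$ on $S$. Then $\partial''\iota-\iota\tilde\partial$ is a morphism $S\to D''(1)[1/t]$, and so is a multiple of $\iota$. By Lemma~\ref{ext}, we may apply the last part of Lemma~\ref{isotypic} to $D'$ and $T_0$. It shows that $\iota(V)\subset D''(1)_\sigma^+$. Thus $G_2(1)_\sigma^+$ contains $\iota(V[[t]])$, and the weights of $G_2(1)$ at $\sigma$ lie in $w-\Z_{\ge0}$. As $w$ is the lowest weight of $G_1$, we are done by Lemma~\ref{regular}(1).
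\end{proof}

\subsection{Generic extensions}

\begin{prop}\label{link}
Let $0\to D'\to D\to D''\to0$ be exact, with $\Delta(D')=\Delta(D'')=1$ and $\Delta(D)\le2$. Suppose that no constituent of $D'$ is isomorphic to $S(a)$, for a constituent $S$ of $D''$ and $a\in\Z$. If $D$ has a saturated submodule $F$ which neither contains $D'$ nor is contained in it, then $D'\succ D''$.
\end{prop}
\begin{proof}
Let $F'=F\cap D'$, and let $F''$ be the saturation of the image of $F$ in $D''$. Then $W'=(D'/F')\otimes F''^\vee$ is a non-zero quotient of $W=D'\otimes D''^\vee$. By Lemma~\ref{euler} and the hypothesis on constituents, the kernel of $W\to W'$ has no $H^2$. So $H^1(W)\to H^1(W')$ is onto.

Equality holds in Lemma~\ref{ext}, so the image of $H^1(W)$ in $H^1(\ad D)$ lies in $\kappa_D(T)$. Base change along $1+\epsilon\partial$ deforms $F$ along with $D$. Hence this image dies in $H^1((D/F)\otimes F^\vee)$.

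After inverting $t$, the map $W\to(D/F)\otimes F^\vee$ factors through an embedding of $W'$. The cokernel of this embedding has no $H^0$, because the constituents of $D$ are pairwise distinct, so that $F$ and $D/F$ have none in common. It follows that $H^1(W')\to H^1(W'[1/t])$ is zero, and so
\[h^0(W'[1/t]/W')\ge h^1(W')\ge n\rk W'.\]
By \eqref{polar}, all the weights of $W'$ are positive integers; that is, $D'/F'\succ F''$. Now $D'/F'$ includes the last graded piece of $D'$, and $F''$ includes the first graded piece of $D''$. The result follows from Proposition~\ref{defect}.
\end{proof}

\section{Bounded substacks of maximal dimension}\label{s:main}

\subsection{Proof of the main theorem}\label{ss:proof}

Let $\cZ$ be as in Theorem~\ref{main}, with a chart $\Spf A$ of relative dimension $c$. We normalise $\cZ$, adjoin the roots of the polynomials of Theorem~\ref{poly}, and normalise again. Let $\cZ'$ be a connected component of the result, with the chart pulled back from $\cZ$. There is then a finite set $\mathcal P$ of functions on $\cZ'$, invertible in $\cO(\cZ')[1/p]$, whose values at any Shilov point are its parameters.

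It suffices to show that $D_\xi$ is regular for one Shilov point $\xi$ of $\cZ'$. Indeed, by Lemma~\ref{regular}(2), the components of the chart on which $D$ is everywhere regular then descend to a non-empty open and closed substack of $\cZ'$; and every $\overline\Z_p$-point of $\cZ$ lifts to the chart of some such $\cZ'$.

Choose $\xi$ so that the transcendence degree $r$ of $\F(\bar x(\xi):x\in\mathcal P)$ over $\F$ is as large as possible, and choose $h_1,\dots,h_r\in\mathcal P$ giving a transcendence basis. Put $L=L_\xi$ and $D=D_{\xi,\Lb}$. Let $T$ be the space of continuous $E$-linear derivations which kill the $h_i$. By the maximality of $r$, the Gauss fibre of the $h_i$ satisfies the hypothesis of Theorem~\ref{rigid}. So by Corollary~\ref{lifts}, the results of Section~\ref{s:dim} apply to $\xi$ and $T$.

\begin{lemma}\label{upper}
We have $\Delta(D)\le r$.
\end{lemma}
\begin{proof}
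The space $T'$ of all continuous $E$-linear derivations of $L$ has dimension $N_d+c$, and a derivation is determined by its restriction to $A$. A lift of $\partial\in T'$ to $D_\xi$ is bounded, by Theorem~\ref{ked}(2). After multiplication by a power of $p$, it therefore trivialises the deformation of $M_\xi$ given by $1+\epsilon\partial:A\to\cO_L[\epsilon]$.

So the pairs consisting of a derivation and a lift embed in the tangent space to $\Spf A\times_{\cX_d}\Spf\cO_L$ along its tautological section, tensored with $L$. As $\cZ\to\cX_d$ is a monomorphism, this fibre product is smooth of relative dimension $c$. Thus $\dim\ker(\kappa_D|T')+h^0(\ad D)\le c$, and so $\dim\kappa_D(T')-h^0(\ad D)\ge N_d$. Finally, $T$ has codimension at most $r$ in $T'$.
\end{proof}

\begin{lemma}\label{filtration}
There is a filtration $0=F_0\subset\dots\subset F_r=D$ by saturated submodules, with graded pieces $D_j$, such that:
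\begin{enumerate}
\item the $x_{F_j}$ are units, whose reductions for $1\le j\le r$ are algebraically independent;
\item $\Delta(D_j)=1$ for $1\le j\le r$, and $\Delta(F_{j+1}/F_{j-1})\le2$ for $1\le j<r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\cZ$ has maximal dimension, $\xi$ reduces to the generic point of an irreducible component of $\cX_{d,\mathrm{red}}$. By \cite[Thms.\ 5.5.12, 6.5.1]{EG23}, such a component is generically maximally non-split of niveau one, with dominant eigenvalue morphism. Concretely, after a finite extension, $\overline M_\xi$ has a unique composition series, with factors of rank one. The set $\{1,\dots,d\}$ indexing them is partitioned into intervals, which we call blocks. The parameters of two factors in the same block have ratio in $\overline\F_p^\times$, and the parameters of factors chosen one from each block are algebraically independent.

Take a composition series of $M_\xi[1/p]$ over $\Lb$. Each of its factors occupies an interval of $\{1,\dots,d\}$. Group together the factors which lie within one and the same block. We obtain a filtration of $D$ with \'etale graded pieces $D_1,\dots,D_{r'}$. The reduced parameter of each factor of $D_j$ is algebraic over $\F(\bar x_{D_j})$. So $r\le r'$ by Lemma~\ref{finite}(2), and if equality holds then (1) holds.

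If one factor is a Tate twist of a later one, then the two meet the same blocks. They therefore lie in a single block, and have been grouped together. Thus $\Hom(D_i,D_j(1))=0$ for $i<j$. By Lemmas~\ref{upper} and~\ref{ext} and Proposition~\ref{defect},
\[r\ge\Delta(D)\ge\sum_j\Delta(D_j)\ge r'.\]
So $r=r'$ and each $\Delta(D_j)=1$. The same inequality for the filtration with $F_j$ omitted gives the rest of (2).
\end{proof}

By Proposition~\ref{defect}, each $D_j$ is regular, and its constituents are Tate twists of one another. By Lemma~\ref{filtration}(1), constituents of different $D_j$ are not isomorphic up to Tate twist. For a saturated submodule $F\subseteq D$, let $\alpha_j(F)\in[0,1]$ be the proportion of the constituents of $D_j$ which occur in $F$, and put $\alpha_{r+1}(F)=0$.

Let $y_j\in\mathcal P$ be the function with value $x_{F_j}$ at $\xi$. If $x\in\mathcal P$ has value $x_F$ at $\xi$, then for $m$ sufficiently divisible and some integer $a$ we have
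\numequation\label{monomial}
x^m=p^a\prod_{j=1}^ry_j^{m(\alpha_j(F)-\alpha_{j+1}(F))}.
\end{equation}
This holds at $\xi$ because parameters modulo $p^\Z$ depend only on constituents, and so it holds on all of $\cZ'$. In the same way, $y_r$ is the parameter of the universal module at every point of $\cZ'$.

\begin{lemma}\label{opposite}
For each $1\le i<r$, there is a saturated submodule $F$ of $D$ with $\alpha_i(F)<\alpha_{i+1}(F)$.
\end{lemma}
\begin{proof}
Suppose not. Let $\cY$ be the connected component containing $\xi$ of the Gauss fibre of the $y_j$ with $j\neq i$, and let $L_1$ be its ground field. The function $y_i$ is invertible in $\cO(\cY)[1/p]$. Choose integers $b\ge0$ and $e>0$ so that the largest absolute value of $g=\varpi^by_i^{-e}$ at a Shilov point of $\cY$ is $1$. Then $g\in\cO(\cY)$, by normality.

We claim that $\bar g(\eta)$ is transcendental over $k_{L_1}$ for some Shilov point $\eta$ of $\cY$. Otherwise $\bar g$ maps each irreducible component of the special fibre to a closed point of the affine line. By connectedness these points coincide, and they are not the origin. Evaluating at $\xi$, we find that $b=0$ and that $\bar y_i(\xi)$ is algebraic over $k_{L_1}$. This contradicts Lemma~\ref{filtration}(1).

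Choose a discrete valuation $v$ of $k_\eta$, trivial on $k_{L_1}$, with $v(\bar g)<0$. By \eqref{monomial} and our supposition, a positive power of each $x\in\mathcal P$ is equal on $\cY$ to $\lambda g^{-q}$, with $\lambda\in L_1^\times$ and $q\ge0$. If $x(\eta)$ is a unit then so is $\lambda$. Hence $v(\bar x(\eta))\ge0$ in all cases. Moreover $v(\bar y_r)=0$, as $y_r\in\cO_{L_1}^\times$. Proposition~\ref{valuative} now shows that $v(\bar g)\ge0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $1\le i<r$, and let $F$ be as in Lemma~\ref{opposite}. Then $\alpha_i(F)<1$ and $\alpha_{i+1}(F)>0$. So the saturated submodule of $F_{i+1}/F_{i-1}$ induced by $F$ neither contains $D_i$ nor is contained in it. By Proposition~\ref{link}, $D_i\succ D_{i+1}$. Thus $D_1\succ\dots\succ D_r$, and $D$ is regular by Lemma~\ref{regular}(1).
\end{proof}

\subsection{Proofs of the corollaries}\label{ss:cors}

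\begin{proof}[Proof of Corollary~\ref{cor:char}]
One direction is Theorem~\ref{main}. For the other, a de Rham representation with regular weights lies on some $\cX_d^{\mathrm{ss},\lambda,\tau}$ with $\lambda$ regular, and twisting by a character is an automorphism of $\cX_d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Enlarge $E$ so that the irreducible components of $\Sp A[1/p]$ are geometrically irreducible, and fix one of them, say $Z$. By Theorem~\ref{main} the differences of the weights are constant on $Z$, and by hypothesis so are their sums. So after twisting by a single character, all the points of $Z$ are potentially semistable of one regular Hodge type $\lambda$.

Each of the countably many inertial types $\tau$ defines a closed analytic subset of $Z$, and these subsets cover its classical points. By Noether normalisation and Baire's theorem, one of them is the whole of $Z$. Since $A$ is reduced and $\cO$-flat, and has finitely many components, the corollary follows.
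\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:anab}]
Let $\chi$ be a de Rham character of an open subgroup of $G_{K'}$. Write $\chi=\chi_1\chi_2^{-1}$, where each $\chi_i$ is de Rham, with pairwise distinct and non-zero labelled weights. Then $1\oplus\operatorname{Ind}\chi_i$ is de Rham with regular weights. By Corollary~\ref{cor:char}, its pull-back along $\alpha$ is de Rham up to twist, and hence de Rham, as it has a trivial summand. So $\chi\circ\alpha$ is de Rham.

In particular, $\alpha$ pulls back every Lubin--Tate character of every open subgroup to a Hodge--Tate character. By \cite[Thm.\ 3.3]{Hos}, an isomorphism with this property is induced by an isomorphism of fields.
\end{proof}

\end{document}
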